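\documentclass[aps,pra,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\N}{\mathcal N}
\newcommand{\Z}{\mathcal Z}
\newcommand{\la}{\lambda}
\newcommand{\ph}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Decay of a Metastable Bose-Einstein Condensate to Lee-Huang-Yang Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the decay law of a uniform condensate with two-body losses from the many-body master equation, in the thermodynamic limit and one order beyond mean field. The pair potential is fixed, and its real part is bounded by a multiple of its absorbing part. We prove that the gas stays condensed while any fixed fraction of the atoms is lost, with a depletion of order $\sqrt{n|a|^3}$, where $a$ is the complex scattering length. We obtain the limiting momentum distribution and the exact correction of that order to $\dot n=-Gn^2$. For weak losses the correction is $\mathcal C\sqrt{n|a|^3}$, where $\mathcal C$ rises during the decay from the ground state value $64/(3\sqrt\pi)$ to $4\pi^{3/2}$.
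\end{abstract}

\maketitle

Bose-Einstein condensation of helium in the $2^3S_1$ state was achieved in 2001 \cite{Pereira,Robert}. Such a condensate destroys itself through inelastic collisions. In \cite{Pereira} its decay was fitted with the mean-field law $\dot N=-G\int n^2$ to bound the rate constant $G$. Later experiments measured the rate constants \cite{Sirjean,Tychkov}, and the analysis of \cite{Sirjean} included the quantum depletion, computed at equilibrium \cite{Kagan}. Such analyses assume that the decaying gas remains a condensate and that its correlations are known.

Several groups have studied these assumptions. The closest work is that of Wang, Liu and Shi \cite{Wang,Liu}. Using the Bogoliubov approximation, with coupling constants renormalized by hand, they obtained Eqs.~(\ref{bog}) below and predicted a correction of Lee-Huang-Yang order \cite{LHY} to the loss rate. They evaluated it in the stationary state at frozen density. Rigorous results concern other situations. Without losses, the Gross-Pitaevskii equation and the fluctuations around it have been derived for clouds whose size is comparable to the healing length \cite{ESY,BOS,COS}. In the thermodynamic limit, the Hartree equation has been derived at weak coupling \cite{Ferretti}, and recent preprints establish condensation and the Bogoliubov depletion in the hard-sphere ground state \cite{OpenAI}. For open systems, leading-order mean-field limits are known at fixed particle number \cite{Guo,Amini}.

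Here we prove the decay law together with its first correction, for a fixed potential and an arbitrarily large volume. We know of no earlier proof at this order for a gas with losses. As in \cite{RS,BOS}, we count the excitations around a coherent state and compensate for the short-range pair correlations. The usual control through the conserved energy is not available. We replace it by the losses themselves, which remove excited pairs at short distance. The work is entirely theoretical.

We set $\hbar=2m=1$. The atoms interact through an even, smooth, compactly supported potential
\begin{equation}
U=V-iw,\qquad w\ge0,\quad w\not\equiv0,\quad |V|\le K_0w, \label{hyp}
\end{equation}
where $K_0$ is any constant. The real part $V$ may have either sign and may support bound states. Let $f=1-\omega$ solve $(-2\nabla^2+U)f=0$ with $\omega(z)\simeq a/|z|$ at infinity \cite{noteF}, and put
\[
g=\int Uf=8\pi a,\qquad \gamma=-\im g=\int w|f|^2>0 .
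\]
The variable $z$ is measured in units of $|a|$. If $n_0$ is the initial condensate density, the large parameter is $\la=(n_0|a|^3)^{-1/2}$. Positions $x$ are measured in units of $\la|a|$, and times in the corresponding unit, so that $n_0$ becomes $\la$. The gas fills a periodic box of side $L$. We write $x_\pm=x\pm z/2\la$, $A=\psi_{x_+}\psi_{x_-}$ and $\iint=\int_{\rm box}dx\int dz$. With $K$ the kinetic energy, the master equation is
\begin{equation}
\dot\rho=-i(H_{\rm eff}\rho-\rho H_{\rm eff}^\dagger)+\frac1\la\iint w\,A\rho A^\dagger,\qquad
H_{\rm eff}=K+\frac1{2\la}\iint U A^\dagger A. \label{master}
\end{equation}

The mean-field amplitude solves $i\dot\ph=g|\ph|^2\ph$ with $\ph(0)=1$, so that $\nu=|\ph|^2=1/(1+2\gamma t)$. We define $b_x=\psi_x-\la^{1/2}\ph$, and $n_p^\la=\av{b_p^\dagger b_p}$, $m_p^\la=\av{b_pb_{-p}}$ for its plane-wave modes. The symbol $\int_p$ means $L^{-3}\sum_p$ in the box and $\int d^3p/(2\pi)^3$ in the limit.

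Initially $b$ is in a centered, translation-invariant Gaussian state, with the mode $p=0$ in its vacuum. The other modes have moments $n_p(0)$, $m_p(0)$ that are even, continuous for $p\neq0$ and independent of $\la$ and $L$, with $n_p(0)\le C/[p^2(1+p^2)]$. This covers the ideal condensate, the Bogoliubov ground state, and Bogoliubov thermal states with $k_BT$ of the order of the chemical potential. Let $n_p(t)$ and $m_p(t)$ solve
\begin{equation}
\dot n_p=-4\gamma\nu n_p-2\im(\bar g\bar\ph^2m_p),\qquad
i\dot m_p=2(p^2+2g\nu)m_p+g\ph^2(1+2n_p), \label{bog}
\end{equation}
and put
\[
\tilde n=\int_pn_p,\qquad Q=\int_p\Big[n_p+\frac{\re(\bar\ph^2m_p)}{\nu}+\frac{\nu\re g}{2p^2}\Big].
\]
In time integrals of $Q$, the integration over time is done first, and the result is finite \cite{noteQ}.

\medskip
\noindent{\bf Theorem.} {\it Let $\la\to\infty$ and $L\to\infty$ in any manner, for instance with the thermodynamic limit taken first. Fix $t\ge0$. Then $\int_pc(p)n_p^\la(t)\to\int_pc(p)n_p(t)$ for every bounded continuous $c$, and the density of atoms with nonzero momentum tends to $\tilde n(t)$. The total density $n(t)$ obeys}
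\begin{equation}
\frac{\la}{n(t)}-\frac{\la}{n(0)}=2\gamma t+\frac{4\gamma}{\la}\int_0^t\frac{Q(s)}{\nu(s)}\,ds+o(1/\la). \label{law}
\end{equation}

The first term is the law used in \cite{Pereira}, with $G=8\pi\hbar|\im a|/m$ in ordinary units. The second term and the depleted fraction $\tilde n/\la\nu$ are of order $\sqrt{n_0|a|^3}$. They depend on $U$ only through $a$.

\medskip
The first step of the proof is an exact equation of motion. We write $(X,X')=\av{X^\dagger X'}$ and $\|X\|^2=(X,X)$, and denote the operator norm by $\|X\|_{\rm op}$. For a function $h$ on $\mathbb R^3$, periodized on the box, $b(h)=\int h\,b$. Constants $C$ are independent of $\la$ and $L$ and are uniform on a fixed time interval. We split the pair operator as
\begin{equation}
A=\la\ph^2f(z)+\la^{1/2}Z,\qquad
Z=\la^{-1/2}b_{x_+}b_{x_-}+\la^{1/2}\ph^2\omega(z)+R,\qquad R=\ph\,(b_{x_+}+b_{x_-}). \label{Z}
\end{equation}
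The state stays translation invariant, so $\N=\|b_x\|^2=\int_pn_p^\la$ and $\Z^2=\int w\|Z\|^2dz$ do not depend on $x$. By (\ref{hyp}), $\int|U|\,\|Z\|\,dz\le C\Z$ and $\int|U|\,\|Z\|^2dz\le C\Z^2$.

For an operator $X$ built from $b$ and $b^\dagger$, Eq.~(\ref{master}) gives \cite{noteD}
\begin{equation}
i\frac{d\av X}{dt}=\av{i\partial_tX+[X,H]}+\frac12\iint\Big\{U\,([Z,X^\dagger],Z)-\bar U\,(Z,[Z,X])\Big\}, \label{eom}
\end{equation}
where $\partial_t$ acts at fixed $b$, and
\[
H=K+S+S^\dagger,\qquad S^\dagger=\frac{\ph^2}2\iint Uf\,b^\dagger_{x_+}b^\dagger_{x_-}.
\]
Indeed, moving $X$ between $A^\dagger$ and $A$ cancels the jump term and leaves only the commutators $[A,X]$ and $[A,X^\dagger]$. The number $\la\ph^2f$ in the remaining factor $A$ then gives $S+S^\dagger$ and a term linear in $b$. The linear term is canceled by the motion of $\ph$.

For an even $\sigma\in C_c^\infty$, let $u=(-2\nabla^2)^{-1}\sigma$ be the solution vanishing at infinity, $\sigma_0=\int\sigma$, and
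\begin{equation}
Y_x=\la^{1/2}\int dz\,\big[\sigma\,(Z-R)+uUZ\big]. \label{Y}
\end{equation}
Apply (\ref{eom}) to $X=L^{-3}\int b_x^\dagger b_x$, for which $L^3[Z,X]=2Z-R-2\la^{1/2}\ph^2\omega$. We find
\begin{equation}
\dot\N=-2\Z^2-\im\int U\,(R,Z)\,dz-2\im(\bar\ph^2\av Y),\qquad \sigma=\overline{Uf},\quad u=\bar\omega. \label{Ndot}
\end{equation}
The term of order $\la$ has dropped out because $\int\sigma\omega=2\int|\nabla\omega|^2$ is real. The term $-2\Z^2$ is the gain provided by the losses. The last term is apparently of order $\la^{1/2}$.

\medskip
The second step shows that $\av Y$ is essentially a time derivative. Let $\chi$ be the square of a smooth radial function, with $0\le\chi\le1$, equal to 1 for $|p|\le1$ and to 0 for $|p|\ge2$. For $P\ge1$ put
\[
\chi_P=\chi(p/P),\qquad I_P=\int\frac{d^3p}{(2\pi)^3}\frac{\chi_P}{2p^2},\qquad
M_P=\int_p\chi_Pm_p^\la+g\ph^2I_P,\qquad \N_>=\int_p(1-\chi_{P/4})n_p^\la .
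\]
We shall construct a bounded operator $F$ such that $|\av F|\le CP^{-1/2}\N^{1/2}$ and
\begin{equation}
\Big|\av Y-i\frac{d\av F}{dt}-\sigma_0M_P\Big|\le C\N_>+\big(CP^{-1/2}+o(1)\big)(1+\N+\Z^2). \label{key}
\end{equation}
Here $C$ is independent of $P$, and $o(1)$ refers to $\la,L\to\infty$ at fixed $P$. The natural candidate annihilates a pair with the kernel $\hat\kappa(p)=(1-\chi_P)\hat\sigma(p/\la)/2p^2$. Its derivative involves fourth moments of $b$, which we do not control in a large box. We therefore truncate it at each scale.

For $q=P,2P,4P,\dots$, let $\hat\kappa_q=(\chi_{2q}-\chi_q)\hat\sigma(p/\la)/2p^2$ and $c_q=Cq^{-2}(1+q/\la)^{-6}$, with $C$ so large that $|\hat\kappa_q|\le c_q$. Take a smooth radial $\eta$ equal to 1 for $1\le|p|\le4$ and supported in $1/2\le|p|\le8$. Then
\[
\hat e_{q\pm}=\eta(p/q)\pm\hat\kappa_q/4c_q\qquad\text{satisfies}\qquad\sum_{q,\pm}\pm c_q\hat e_{q\pm}^2=\hat\kappa .
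\]
The functions $\hat e_{q\pm}(q\,\cdot)$ are even and uniformly smooth, and the $L^2$ norm of $e_{q\pm}$ is comparable to $q^{3/2}$. From now on the sign is included in the label $q$.

For later use we introduce a weight $\theta(x)$ and an integer $J$. Let $x_j$, $0\le j<J$, be the point $x$ shifted by $j\ell/q$ along an axis. The constant $\ell$ is independent of $J$ and so large that, for large $L$, the Gram matrix of the normalized functions $e_q(\cdot-x_j)$ lies between $1/2$ and $2$. We require $P\ge(J-1)\ell$. With $\Theta$ the projector on the vacuum of these $J$ modes, define
\[
B_{q,x}=\pm\frac{c_q}J\sum_j\theta(x_j)\,b\big(e_q(\cdot-x_j)\big)^2,\qquad F_{q,x}=\Theta B_{q,x},
\]
and
\[
F=\sum_q\int dx\,F_{q,x},\qquad B=\sum_q\int dx\,B_{q,x}=\int dy\,dy'\,\kappa^\theta(y,y')\,b_yb_{y'} .
\]
The operator $F_{q,x}$ maps a two-particle state of the $J$ modes to their vacuum. Hence
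\[
\|F_{q,x}\|_{\rm op}\le CJ^{-1/2}\alpha,\qquad \alpha=q(1+q/\la)^{-6}\sup_{|y|\le1}|\theta(x+y)| .
\]
Our weights will satisfy $\int\alpha\,dx\le Cq(1+q/\la)^{-6}$. It follows that
\begin{equation}
\|F\|_{\rm op}\le C\la J^{-1/2},\qquad C\ \text{independent of }J. \label{op}
\end{equation}
Other constants may depend on $J$.

Let $b_j$ be the annihilation operators of an orthonormal basis $\phi_j$ of the $J$ modes, and $\N_q$ the part of $\N$ with $q/2\le|p|\le8q$. We denote by $v$ any function whose Fourier transform is supported in this band and bounded by $Cq^{-3/2}$. Translation invariance gives
\begin{equation}
\|b_j\|+\|b(v)\|\le Cq^{-3/2}\N_q^{1/2}. \label{band}
\end{equation}
A bounded operator $O$ on the $J$ modes that annihilates their vacuum obeys $\|O\|\le\|O\|_{\rm op}\sum_j\|b_j\|$. In particular $\|F\|\le CP^{-1/2}\N^{1/2}$. We now insert $F$ in (\ref{eom}) and estimate the three contributions.

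(i) {\it Kinetic energy.} Up to terms commuting with the $J$ modes, $K/q^2$ consists of a quadratic form in these modes with bounded coefficients and of terms $b_j^\dagger b(v)+{\rm h.c.}$ Put $T=F_{q,x}-B_{q,x}=-(1-\Theta)B_{q,x}$.
The commutator of $T$ with the quadratic form is annihilated by $\Theta$ on both sides, and is bounded by $C\alpha$ times the number operator of the $J$ modes. The commutator $[T,b_j^\dagger]$ is annihilated by $\Theta$ on the left and grows at most like the square root of this number. The commutator $[T,b_j]$ is bounded and annihilates the vacuum. Each term therefore supplies two factors (\ref{band}), and $|\av{[T,K]}|\le C\alpha q^{-1}\N_q$. Summing gives $|\av{[F-B,K]}|\le C\N_>$.

(ii) {\it Pair terms.} Since $\widehat{Uf}(p/\la)$ is bounded, $S^\dagger$ splits in the same way into a part within the $J$ modes, terms $b_j^\dagger b(v)^\dagger$, and a commuting part. The commutators of $F_{q,x}$ with polynomials in its own modes have operator norm at most $C\alpha$. The inner parts of $S$ and $S^\dagger$ give commutators that annihilate the vacuum, once the vacuum value of $B_{q,x}S^\dagger$ is subtracted. The mixed parts contain a factor $b(v)$ on the right or $b(v)^\dagger$ on the left. Thus each term supplies one factor (\ref{band}), and
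\[
\av{[F,S+S^\dagger]}=\ph^2\iint\kappa^\theta(x_+,x_-)Uf+O(P^{-1/2}\N^{1/2}).
\]

(iii) {\it Collisions.} We use
\[
[A,X]=[b_{x_+},X]\psi_{x_-}+[b_{x_-},X]\psi_{x_+}+[b_{x_+},[b_{x_-},X]],
\]
with $X=F_{q,x'}$ or its adjoint. Put $\phi=\sum_j|\phi_j|$, so that $\int\phi\le Cq^{-3/2}$ and $\int\phi^2\le C$. The single commutators have operator norm at most $C\alpha\phi(x_\pm)$, while $\|\psi_x\|\le\la^{1/2}+\N^{1/2}$. The double commutator has operator norm at most $C\alpha\phi(x_+)\phi(x_-)$. It annihilates the vacuum, except that for the adjoint one must first subtract twice the conjugate kernel of $B_{q,x'}$. Therefore
\[
\int dx\,\Big\{\big\|[Z,F^\dagger]-2\la^{-1/2}\overline{\kappa^\theta}(x_+,x_-)\big\|+\big\|[Z,F]\big\|\Big\}\le CP^{-1/2}(1+\N^{1/2}).
\]

Up to errors allowed in (\ref{key}), we have obtained
\begin{equation}
i\frac{d\av F}{dt}\simeq\av{[B,K]}+\iint\kappa^\theta(x_+,x_-)\,U\big(\ph^2f+\la^{-1/2}\av Z\big). \label{main}
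\end{equation}
Now take $J=1$ and $\theta=L^{-3}$. Then $L^3\kappa^\theta$ is the periodization of $\kappa$. Uniformly in $\la$ one has $|\kappa(y)|\le C|y|^{-4}$ for $|y|\ge1$, because the fourth derivatives of $\hat\kappa$ are integrable. On the support of $U$ this gives
\[
L^3\kappa^\theta(x_+,x_-)=\la u(z)-\sigma_0I_P+o(1).
\]
Moreover
\[
\av{[B,K]}=\int\sigma\av{b_{x_+}b_{x_-}}dz-\sigma_0\int_p\chi_Pm_p^\la+o(1)(1+\N).
\]
We express $b_{x_+}b_{x_-}$ through (\ref{Z}). The terms of order $\la$ in (\ref{main}) cancel, since $\int uUf=\int u(-2\nabla^2\omega)=\int\sigma\omega$. What remains is (\ref{key}).

\medskip
The third step bounds the depletion. We insert (\ref{key}) in (\ref{Ndot}), where $\sigma_0=\bar g$. The term $I_P$ drops out of the imaginary part, and
\begin{align}
\frac d{dt}\big[\N+2\re(\bar\ph^2\av F)\big]={}&-2\Z^2-\im\int U(R,Z)\,dz-2\im\Big(\bar g\bar\ph^2\int_p\chi_Pm_p^\la\Big)\nonumber\\
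&+O\Big(\N_>+\big(P^{-1/2}+o(1)\big)(1+\N+\Z^2)\Big). \label{bal}
\end{align}
We have $|\int U(R,Z)|\le C\N^{1/2}\Z$ and $\int_p\chi_P|m_p^\la|\le C_P(1+\N)$. For a large fixed $P$, the right side is thus at most $-\Z^2+C(1+\N)$. Gronwall's lemma gives
\begin{equation}
\N(t)+\int_0^t\Z^2ds\le C. \label{apriori}
\end{equation}
This already shows that the gas remains condensed, with a depleted fraction $O(1/\la)$ uniformly in the volume.

\medskip
The fourth step identifies $Z$. We call test functions those whose Fourier transforms lie in $C_c^\infty$, depend smoothly on time and have a fixed support. Let $h$ and $\theta$ be test functions, and $W=W(h)=\exp[b(h)-b(h)^\dagger]$. We claim that
\begin{equation}
\la^{-1/2}\int_0^tds\int dx\,\theta(x)\av{WY_x}\to0. \label{weak}
\end{equation}
Apply (\ref{eom}) to $WF$, with $P$ so large that $W$ commutes with all the modes in the bands. The estimates (i)--(iii) then hold with $W$ inserted on the left. The new terms are those in which $\partial_t$ or a commutator acts on $W$, and the term $\partial_tF$.

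The terms from $\partial_t$ and $[W,H]$ are bounded, by (\ref{apriori}) and the bound on $\|F\|$. Since $\psi_xW^\dagger=W^\dagger(\psi_x+\bar h(x))$, the new part of $[Z,W^\dagger F^\dagger]$ is
\[
\la^{-1/2}W^\dagger\big[\bar h(x_+)\psi_{x_-}+\bar h(x_-)\psi_{x_+}+\bar h(x_+)\bar h(x_-)\big]F^\dagger .
\]
We write $\psi_yF^\dagger=\la^{1/2}\ph F^\dagger+F^\dagger b_y+[b_y,F^\dagger]$. One has $\|F^\dagger\|\le C_J$ \cite{noteC} and $\int\|[b_y,F^\dagger]\|_{\rm op}dy\le C_J$. With (\ref{op}), the norm of the new part, integrated over $x$, is at most $C_J+C\la^{1/2}J^{-1/2}$. The same bound holds for $[Z,WF]$.

It remains to evaluate the terms (\ref{main}). In terms of the total and relative momenta $r$ and $k$, the kernel of $B$ is $\hat\theta(r)\sum_q\pm c_q\hat e_q(k+r/2)\hat e_q(k-r/2)$. The sum is even in $r$, so it equals $\hat\kappa(k)+O((1+|k|)^{-4})$. The kernel of $[B,K]$ has an extra factor $2k^2+r^2/2$ and equals $\hat\theta(r)[\hat\sigma(k/\la)+O((1+|k|)^{-2})]$. All derivatives of these remainders obey the same bounds.

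It follows, first, that $\kappa^\theta(x_+,x_-)-\la\theta(x)u(z)$ is bounded in $L^1(dx)$. Second, $[B,K]$ differs from $\iint\theta\sigma\,b_{x_+}b_{x_-}$ by a pair operator whose kernel $k_0$ is bounded in every polynomially weighted $L^2$ space. Its contribution is at most
\[
\int dy\,\|b(k_0(y,\cdot))^\dagger W^\dagger\|\,\|b_y\|\le C_J .
\]
The terms of order $\la$ cancel as before, and we obtain
\[
i\frac{d\av{WF}}{dt}=\int\theta\av{WY_x}dx+O\big((C_J+C\la^{1/2}J^{-1/2})(1+\Z)\big).
\]
We integrate in time, divide by $\la^{1/2}$, and let first $\la,L\to\infty$ and then $J\to\infty$. This proves (\ref{weak}).

We need two choices of $\sigma$. For $\sigma=Uf$ one has $u=\omega$, $\sigma+uU=U$ and $\sigma_0=g$. For $\sigma=-\im(Uf)$ one has $u=\im f$, $\sigma+uU=w\bar f$ and $\sigma_0=\gamma$. Therefore
\begin{equation}
\int_0^tds\,\Big\langle W\Big[\iint\theta(x)\zeta(z)Z-2\ph\,b(\theta)\int\zeta f\Big]\Big\rangle\to0
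\qquad\text{for }\zeta=U\text{ and }\zeta=w\bar f. \label{ope}
\end{equation}
In this weak sense, $Z$ can be replaced by $2\ph f(z)b_x$.

\medskip
The fifth step identifies the limiting state. We have $[Z,W^\dagger]=2\ph\bar h(x)W^\dagger$ and $[Z,W]=-2\ph\bar h(x)W$, up to errors whose norms have integral $O(\la^{-1/2})$. Equations (\ref{eom}) and (\ref{ope}) give
\[
i\frac{d\av W}{ds}=\av{i\partial_sW+[W,H]}+2g\nu\av{Wb(h)}+2\bar g\nu\av{b(h)^\dagger W},
\]
up to terms whose integrals against smooth functions of time tend to zero. In $H$ we may replace $\widehat{Uf}(p/\la)$ by $g$. This is then the equation of the quadratic master equation with Hamiltonian
\[
\sum_p\Big[(p^2+2\nu\re g)b_p^\dagger b_p+\tfrac12\big(g\ph^2b_p^\dagger b_{-p}^\dagger+{\rm h.c.}\big)\Big]
\]
and one-body loss rate $4\gamma\nu$. Its solution is the centered Gaussian state with the moments (\ref{bog}).

Given $h$ at time $t$, solve $i\partial_sh=\nabla^2h-2g\nu h-\bar g\bar\ph^2\bar h$ backwards. The solution is a test function, and all terms $\av{Wb(\cdot)}$ and $\av{b(\cdot)^\dagger W}$ cancel. In the limit, $\av W$ thus obeys the same scalar linear equation as in the Gaussian state, with the same initial value. Hence $\av{W(h)}\to\av{W(h)}_{\rm lim}$ at each time, where ``lim'' denotes that Gaussian state.

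Let $X$ be a finite linear combination of operators $W$. By the Weyl relations, $\|X\|\to\|X\|_{\rm lim}$. Also $(X,b(h))$ and $(X,b(h)^\dagger)$ converge. Indeed, with $\Pi=b(h)-b(h)^\dagger$,
\[
|(X,W(\tau h)-1-\tau\Pi)|\le\tfrac12\tau^2\|\Pi X\|\,\|\Pi\|\le C\tau^2 .
\]
In the Gaussian state, such $X$ approximate any $b(h)+b(h')^\dagger$. The Cauchy-Schwarz inequality then gives
\begin{equation}
\liminf\|b(h)+b(h')^\dagger\|\ge\|b(h)+b(h')^\dagger\|_{\rm lim}. \label{lsc}
\end{equation}

\medskip
The sixth step shows that no excitations escape to large momenta or to rare configurations of large amplitude. Put $D=\N-\tilde n$. Taking $h'=0$ in (\ref{lsc}) and approximating from below, we get $\liminf\int_pc\,n_p^\la\ge\int_pc\,n_p$ for every bounded continuous $c\ge0$. Applying this to $c$ and to $1-c$ gives $D\ge-o(1)$ and
\begin{equation}
\Big|\int_pc\,n_p^\la-\int_pc\,n_p\Big|\le D+o(1)\quad(0\le c\le1),\qquad
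\Big|\int_p\chi_Pm_p^\la-\int_p\chi_Pm_p\Big|\le2D+o(1). \label{def}
\end{equation}
The second bound follows from the first and from (\ref{lsc}), with $\hat h=\chi_P^{1/2}$ and $h'=\pm h,\pm ih$.

Fix $\tau>0$. The functions $n_p(s)$ have an integrable majorant \cite{noteQ}. We can therefore find an average $\beta$ of translates of some $X$, weighted by a test function, such that $\|b_{x=0}-\beta\|_{\rm lim}\le\tau$ on the whole time interval. At $x=0$ write
\[
Z=2\ph f\beta+Z',\qquad R=2\ph\beta+R',\qquad \Z'^2=\int w\|Z'\|^2dz .
\]
Expanding the square gives $\|R'\|^2\le4(D+\tau^2)+o(1)$. We also have the identities
\begin{align}
\Z^2&=4\gamma\nu\|\beta\|^2+4\re\Big[\bar\ph\int w\bar f\,(\beta,Z')\Big]+\Z'^2, \label{Zsq}\\
\int U(R,Z)&=4g\nu\|\beta\|^2+2\bar\ph\int U(\beta,Z')+2\ph\int Uf\,(R',\beta)+\int U(R',Z').\nonumber
\end{align}
Translation invariance moves the average in $\beta$ onto $Z'$ or $R'$. By (\ref{ope}) and the fifth step, the terms linear in $Z'$ or $R'$ then have time integrals $O(\tau)+o(1)$. Furthermore $\|\beta\|^2=\tilde n+O(\tau)+o(1)$, and the last term is at most $\Z'^2+C(D+\tau^2)+o(1)$ in modulus.

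After time integration, the first two terms on the right of (\ref{bal}) are thus bounded above by $-4\gamma\nu\tilde n-\Z'^2+CD$, up to $O(\tau)+o(1)$. We treat the other terms with (\ref{apriori}) and (\ref{def}), and subtract the integrated equation for $\tilde n$ that follows from (\ref{bog}). This gives
\begin{equation}
D(t)+\int_0^t\Z'^2ds\le C\int_0^tD\,ds+C\tau+\epsilon_P+o(1), \label{gron}
\end{equation}
where $\epsilon_P\to0$ as $P\to\infty$, and $C$ is independent of $P$ and $\tau$.

Along any sequence of $\la$ and $L$, the function $\bar D=\limsup D$ is bounded and nonnegative. Fatou's lemma, followed by $\tau\to0$ and $P\to\infty$, gives $\bar D(t)\le C\int_0^t\bar D$. Hence $D\to0$.

By (\ref{def}), this proves the convergence of the momentum distribution. The limit has no mass at $p=0$, so the density of atoms with $p\neq0$ tends to $\tilde n$. Equations (\ref{Zsq}) and (\ref{gron}) also show that $\Z^2\to4\gamma\nu\tilde n$ when integrated against a smooth function of time.

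\medskip
The last step is the decay law. From (\ref{master}) and (\ref{Z}),
\[
\dot n=-\frac2\la\int w\|A\|^2dz=-2\la\gamma\nu^2-4\la^{1/2}\re\Big[\bar\ph^2\int w\bar f\av Z\,dz\Big]-2\Z^2 .
\]
Put $\delta=n-\la\nu=2\la^{1/2}\re(\bar\ph\av{b_x})+\N$. For $\sigma=-\im(Uf)$, Eq.~(\ref{Y}) reads $\av Y=\la^{1/2}[\int w\bar f\av Z-2\gamma\ph\av{b_x}]$. Hence, exactly,
\[
\nu^2\frac d{dt}\frac{\delta}{\nu^2}=4\gamma\nu\N-2\Z^2-4\re(\bar\ph^2\av Y).
\]
We divide by $\nu^2$, insert (\ref{key}) with $\sigma_0=\gamma$, and integrate in time. The term containing $F$ is $O(P^{-1/2})$ after an integration by parts. Letting $\la,L\to\infty$ and then $P\to\infty$ gives
\[
\frac{\delta(t)}{\nu(t)^2}-\delta(0)\to-4\gamma\int_0^t\frac Q\nu\,ds .
\]
Since $\la/n=1/\nu-\delta/\la\nu^2+O(\la^{-2})$, this is (\ref{law}). The theorem is proved.

\medskip
The correction can be evaluated when the losses are weak. Suppose that $\re a>0$, that the gas starts in the Bogoliubov ground state for the coupling $\re g$, and that $\varepsilon=\gamma/\re g\to0$ at a fixed final value of $\nu$. Let
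\[
y=\frac{p^2}{\nu\re g},\qquad E=\sqrt{y(y+2)},\qquad \mu=\frac{\bar\ph^2m_p}\nu .
\]
Define a real $\xi$ and a complex $\Psi$ by
\[
n_p+\tfrac12\pm\re\mu=(y/E)^{\pm1}(\xi\pm\re\Psi),\qquad \im\Psi=\im\mu .
\]
Initially $\xi=1/2$ and $\Psi=0$. With primes denoting derivatives in $\ln(1/\nu)$, so that $y'=y$, Eqs.~(\ref{bog}) become
\[
\xi'=-2\xi+\frac{y+1}E-\frac{y+3}{y+2}\re\Psi,\qquad
\Psi'=-\Big(2+\frac{iE}\varepsilon\Big)\Psi+\frac1E-\frac{y+3}{y+2}\,\xi .
\]
Gronwall's lemma gives $\xi,\Psi=O(1+1/E)$ uniformly in $\varepsilon$, and an integration by parts gives $\Psi\to0$ at fixed $p$. For $y\ge1$ it gives $\Psi=O(\varepsilon/y)$. Since the source of $\Psi$ is real, a second integration by parts shows that smooth time integrals of $\re\Psi$ are $O(\varepsilon^2/y^2)$. Hence $\xi-\frac12=O(y^{-2})$.

The time-integrated integrand of $Q$ is thus $O(1/y)$ at small $y$ and $O(1/y^2)$ at large $y$, and dominated convergence allows us to drop $\Psi$. The remaining equation for the quasiparticle number $\xi-\frac12$ is the one known for one-dimensional quasicondensates \cite{Bouchoule}. Its solution is
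\[
2\xi=1+\frac{\Phi(y)-\Phi(\nu y)}{y^2},\qquad \Phi(y)=(y-1)E-y^2+\operatorname{arcosh}(1+y).
\]
The integrand of $Q$ becomes $[\operatorname{arcosh}(1+y)-\Phi(\nu y)]/2yE$. In (\ref{law}) we may therefore put $Q=\frac12\mathcal C(\nu)\nu^{3/2}$. In ordinary units this is the integrated form of
\begin{equation}
\dot n=-Gn^2\Big[1+\mathcal C(n/n_0)\sqrt{n|a|^3}\Big],\qquad
\mathcal C(\nu)=4\pi^{3/2}-4\sqrt{\frac2\pi}\int_0^\infty\frac{\Phi(\nu y)\,dy}{y\sqrt{y+2}}. \label{C}
\end{equation}
The first term comes from the substitution $y=2\sinh^2s$ and from $\int_0^\infty s\,ds/\sinh s=\pi^2/4$.

The function $\Phi$ increases from $\Phi(0)=0$, so $\mathcal C$ grows throughout the decay. At $\nu=1$ the integral equals $\pi^2/\sqrt2-8\sqrt2/3$, which gives the ground state value $\mathcal C=64/(3\sqrt\pi)\simeq12.0$. As $\nu\to0$, $\mathcal C\to4\pi^{3/2}\simeq22.3$. The frozen-density formula of \cite{Wang} gives $8\sqrt\pi\simeq14.2$ for weak losses. It differs from ours because the quasiparticles relax on the same time scale as the density.

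These results have definite limits. The gas is uniform, three-body losses are absent, and no rate is obtained for the remainder in (\ref{law}). Condition (\ref{hyp}) defines a class of model potentials, and we do not claim it for the helium dimer. The dilute limit is taken at fixed $\varepsilon$. Spin-polarized $^4$He$^*$, with $a\simeq7.5$ nm \cite{Moal} and $G\sim10^{-14}$ cm$^3$/s \cite{Tychkov}, has $\varepsilon\sim10^{-6}$--$10^{-5}$, well below $\sqrt{na^3}\sim10^{-3}$. Equation (\ref{C}) should therefore not be used to correct the data of \cite{Pereira}. It concerns stronger losses, such as those near an optical Feshbach resonance \cite{Liu}.

In conclusion, we have shown that a condensate with two-body losses survives its own decay in the thermodynamic limit, and we have determined its depletion and its density to Lee-Huang-Yang order. The correction to the loss rate depends on the history of the gas, and for weak losses it ends up $3\pi^2/16$ times larger than the ground state value. Extending the proof to a trap, and to losses slow enough for the quasiparticles to thermalize, remains open.

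\begin{thebibliography}{99}
\bibitem{noteF} The solution exists and is unique by the Fredholm alternative. A decaying solution $f_0$ of the homogeneous problem obeys $2\int|\nabla f_0|^2+\int U|f_0|^2=0$. The imaginary part and (\ref{hyp}) give $Uf_0=0$, hence $f_0=0$. The formula for $\gamma$ is the imaginary part of $\int U|f|^2=g-2\int|\nabla\omega|^2$. If $\gamma$ vanished, we would have $Uf=0$, then $f=1$ and $w=0$.
\bibitem{noteQ} Let $n_p^*$ be the maximum of $n_p$ on the time interval. Equations (\ref{bog}) describe a quantum state, so $|m_p|^2\le n_p(n_p+1)$. For bounded $p$, Gronwall's lemma gives $n_p^*\le C(1+n_p(0))$. For large $p$, the second equation and an integration by parts show that smooth time integrals of $m_p+g\ph^2/2p^2$ are $O(p^{-2}(n_p^*+\sqrt{n_p^*}))$. The term $g\ph^2/2p^2$ does not contribute to the first equation, which then gives $n_p^*\le C(n_p(0)+p^{-4})$. All these bounds are integrable.
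\bibitem{noteD} At fixed $\la$ and $L$ there is no domain problem. The atom number never increases, all its moments are finite initially, and the interaction is bounded in each sector. Every $X$ that we use is bounded by a polynomial in the atom number, and so is $[X,K]$.
\bibitem{noteC} The operator $F_{q,x}$ is an integral of Weyl operators of its $J$ modes, with a weight equal to a polynomial times a Gaussian. The commutator of two Weyl operators is bounded by twice the overlap of their modes. Hence $\|[F_{q,x},F_{q,x'}^\dagger]\|_{\rm op}\le C_J\alpha\alpha'(1+q|x-x'|)^{-4}$. For $F_q=\int F_{q,x}dx$ this gives $\|F_q^\dagger\|^2\le\|F_q\|^2+C_J/q\le C_J'/q$, and the square roots are summable over $q$.
\end{thebibliography}

\end{document}
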